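\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\newtheorem{constr}[thm]{Construction}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bG}{\mathbf G}
\newcommand{\Aff}{\mathbb A}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\et}{\text{\rm\'et}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ini}{in}

\begin{document}

\title{Failure of the Grothendieck--Serre principle for bundles of affine planes over regular local rings}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
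Let $R$ be a two-dimensional regular local ring whose residue field has a separable
quadratic extension. We construct an $R$-algebra which is not a polynomial ring, but
becomes a polynomial ring in two variables both over the fraction field of $R$ and over
a quadratic \'etale extension of $R$. The construction also works over $\mathbb R[s,t]$
and over $\mathbb F_q[s,t]$, and it yields examples over smooth complex threefolds.
{\it Thus an \'etale locally trivial bundle of affine planes over a regular base need not
be Zariski locally trivial, in any characteristic.}
\end{abstract}

\section{Main results}\label{sec:main}

Let $R$ be a commutative ring. By a \emph{plane bundle} over $R$ we mean an $R$-algebra
which, locally for the \'etale topology on $\Spec R$, is a polynomial ring in two
variables. It is \emph{trivial} if it is isomorphic to $R[X,Y]$. Write $\bG$ for the sheaf
of groups $S\mapsto\Aut_S(\Aff^2_S)$. By descent, plane bundles over $R$ are classified by
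the pointed set $H^1_\et(R,\bG)$.

The Grothendieck--Serre conjecture predicts that a generically trivial torsor under a
reductive group scheme over a regular local ring is trivial. This is known for all
unramified regular local rings; see \cite{FP}, \cite{Li} and the references there. For local
rings of smooth varieties the same statement holds for every smooth affine group over the
ground field \cite{BCS}. The present paper concerns the corresponding question for the
infinite-dimensional group $\bG$.

Kambayashi \cite{Ka} proved that every plane bundle over a field is trivial. So generic
triviality is automatic, and the question is whether \'etale local triviality implies
Zariski local triviality, that is, whether $\bG$ is special in the sense of Serre \cite{Se}.
By a theorem of Sathaye \cite{Sa} the answer is positive over discrete valuation rings
containing $\mathbb Q$. We show that it is negative in dimension two.

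\begin{thm}\label{thm:main}
Let $R$ be a regular local ring of dimension two, with fraction field $K$, completion
$\widehat R$ and residue field $k$. Assume that $k$ has a separable quadratic extension
(for instance, that $k$ is finite). Then there are a finite \'etale $R$-algebra $R'$ of degree
two and an $R$-algebra $A$ such that
\begin{itemize}
\item[\rm(i)] $A\otimes_RR'\cong R'[X,Y]$ as $R'$-algebras;
\item[\rm(ii)] $A\otimes_RK\cong K[X,Y]$ as $K$-algebras;
\item[\rm(iii)] the $\widehat R$-algebra $A\otimes_R\widehat R$ is not isomorphic to $\widehat R[X,Y]$.
\end{itemize}
In particular, the map
\[
H^1_\et(R,\bG)\to H^1_\et(K,\bG)
\]
has a non-trivial kernel.
\end{thm}

The ring $R$ may have equal or mixed characteristic. Applied to non-closed points, the
theorem gives examples over algebraically closed fields as well.

\begin{cor}\label{cor:varieties}
Let $M$ be an irreducible smooth variety of dimension at least three over any field.
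There are a dense open subscheme $U\subset M$ and an affine morphism $N\to U$ which becomes
isomorphic to $\Aff^2_{U'}$ over an \'etale double cover $U'\to U$, but which is not locally
trivial for the Zariski topology, nor for the Nisnevich topology.
\end{cor}

\begin{proof}
Take a point $x\in M$ of codimension two. Its residue field is a function field of positive
transcendence degree, so it carries a discrete valuation. If $\pi$ is a uniformizer, then
$Z^2+\pi Z+\pi$ defines a separable quadratic extension. Apply Theorem~\ref{thm:main} to
$R=\mathcal O_{M,x}$. By (i) and descent, $A$ is finitely presented. Hence $A$, $R'$ and the
isomorphism (i) spread out to a neighbourhood $U$ of $x$. The morphism
$\Spec\widehat R\to U$ factors through every Nisnevich neighbourhood of $x$. By (iii), the
bundle is non-trivial on each of them.
\end{proof}

There is also a version over the whole affine plane.

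\begin{thm}\label{thm:global}
Let $k'/k$ be a separable quadratic field extension. There is a $k[s,t]$-algebra $A$ such that
$A\otimes_kk'$ is a polynomial ring in two variables over $k'[s,t]$, whereas
$A\otimes_{k[s,t]}k[[s,t]]$ is not a polynomial ring over $k[[s,t]]$.
\end{thm}

One explicit algebra serves for both theorems.

\begin{notation}\label{not:R}
We treat two cases together.
\begin{itemize}
\item[(L)] $R$ is a two-dimensional regular local ring with residue field $k$ and regular
parameters $s,t$. In this case put $\Lambda=R$.
\item[(P)] $R=k[s,t]$ for a field $k$. In this case put $\Lambda=k$.
\end{itemize}
Set $\fm=(s,t)\subset R$ and fix a separable quadratic extension $k'/k$. Lift the minimal
polynomial of a generator of $k'$ to a monic quadratic polynomial over $\Lambda$, and adjoin a
root $\theta$ of it. This gives a local ring $\Lambda'=\Lambda[\theta]$ with residue field $k'$,
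Galois of degree two over $\Lambda$. Set $R'=R\otimes_\Lambda\Lambda'$, and denote the
non-trivial automorphism of $R'/R$ by a bar. The elements $\theta$, $\theta-\bar\theta$ and
$1-4\theta$ are units of $\Lambda'$, since their images in $k'$ are non-zero.

The ring $R'$ is a regular domain of dimension two. Let $K$ and $K'$ be the fraction fields of
$R$ and $R'$. Let $\widehat R$ and $\widehat R'=\widehat R\otimes_RR'$ be the $\fm$-adic
completions, and let $L$ be the fraction field of $\widehat R'$.
\end{notation}

\begin{constr}\label{con:A}
Extend the bar to $K'[u,v]$ and to $L[u,v]$ by the rule $\bar u=v$, $\bar v=u$. Put
\[
\alpha=t^2+st+\theta s^2,\qquad \beta=\bar\alpha=t^2+st+\bar\theta s^2,
\]
\[
V=\frac{s^3v+\beta\,(tu+su^6)}{\alpha^2},\qquad
\bar V=\frac{s^3u+\alpha\,(tv+sv^6)}{\beta^2}.
\]
For each prime $\fp$ of $R'$ of height one, let
$B_\fp=R'_\fp[u,v,V,\bar V]\subset K'[u,v]$. The bar permutes these rings. Define
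\[
A'=\bigcap_\fp B_\fp,\qquad A=\{f\in A'\mid \bar f=f\}.
\]
\end{constr}

Let $\ord$ be the valuation of $L$ given by the order with respect to the maximal ideal of
$\widehat R'$. For $w\in L[u,v]$, let $\nu(w)$ be the least order of a coefficient of $w$. We call
$w$ a \emph{coordinate} if $L[u,v]=L[w,w']$ for some $w'$. Theorems~\ref{thm:main} and
\ref{thm:global} rest on the next two statements.

\begin{thm}\label{thm:split}
There are elements $z_1,z_2$ such that $A'=R'[z_1,z_2]$ and $B_\fp=R'_\fp[z_1,z_2]$ for every
prime $\fp$ of $R'$ of height one. In particular, $K'[z_1,z_2]=K'[u,v]$.
\end{thm}

We may therefore identify $\widehat A'=A'\otimes_R\widehat R$ with the subring
$\widehat R'[z_1,z_2]$ of $L[u,v]$.

\begin{thm}\label{thm:positive}
Let $w\in\widehat A'$ be a coordinate with $\bar w=w$. Then $\nu(w)\ge0$.
\end{thm}

The plan of the paper is the following. Section~\ref{sec:split} contains the proof of
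Theorem~\ref{thm:split}. In Section~\ref{sec:lemma} we prove a lemma on initial forms of
coordinates, and in Section~\ref{sec:positive} we use it to obtain
Theorem~\ref{thm:positive}. Theorems~\ref{thm:main} and \ref{thm:global} are derived in
Section~\ref{sec:final}. In Section~\ref{sec:complements} we show that $\fm$ is the only point
at which $A$ is not locally trivial.

Here is the idea of the proof. Away from $\fm$, the scheme $\Spec A'$ is obtained from the
plane $\Aff^2_{R'}$ by two conjugate affine modifications. Their centres are two families of
embedded lines, one over the divisor $\alpha^2=0$ and one over $\beta^2=0$, and these lines
have different points at infinity. Over $R'$ the two modifications can be straightened out
one after the other. This gives Theorem~\ref{thm:split}, but the resulting trivialization
depends on which one is taken first. A conjugation-invariant coordinate has to deal with both
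at once. It can have $\nu<0$ only by having poles along $\alpha\beta=0$. For such poles to
occur, its point at infinity must move with $(s:t)$ so as to meet both prescribed points.
We show that this motion costs more in degree than the poles gain. Since $\nu(V)=-1$,
invariant coordinates cannot generate $\widehat A'$.

Let us place the result among earlier ones. An \emph{$\Aff^2$-fibration} is a flat finitely
presented algebra all of whose fibres are affine planes. Every plane bundle is one, by
Kambayashi's theorem. Our question is thus the \'etale locally trivial case of the problem of
Dolgachev and Weisfeiler \cite{VD} on the local triviality of such fibrations. Asanuma
\cite{As} found non-trivial $\Aff^2$-fibrations over discrete valuation rings of positive
residue characteristic. They stay non-trivial after \'etale extensions of the valuation ring,
so they are not plane bundles. Dutta, Gupta and Lahiri \cite{DGL} extended Kambayashi's
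theorem to one-dimensional Noetherian domains containing $\mathbb Q$.
Theorem~\ref{thm:global} shows that it does not extend to $\mathbb R[s,t]$, even locally. As
far as we know, it was not known before whether all plane bundles over regular local rings
are trivial. For torsors under algebraic groups, see the survey \cite{Ce}.

Several ingredients of the proof are due to others. Affine modifications are studied in
\cite{KZ1}. Fibrations over a surface are examined through their restriction to the punctured
surface in \cite{KZ2} and \cite{BP}. The inversion of a polynomial modulo nilpotents in
Section~\ref{sec:split} is the device behind Nagata's automorphism \cite{Na} and Russell's
coordinates \cite{Ru}. Lemma~\ref{lem:initial} is an instance of the method of homogenizing
additive group actions, which is due to Makar-Limanov \cite{ML} and to Derksen, Hadas and
Makar-Limanov \cite{DHM}. The plan of showing that invariants of such actions lie in the
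non-negative part of a filtration also comes from that circle of work.

\section{Proof of Theorem~\ref{thm:split}}\label{sec:split}

We have $\alpha-\beta=(\theta-\bar\theta)s^2$. It follows that any two of the four elements
$s,t,\alpha,\beta$ generate an ideal of $R'$ with radical $\fm R'$. Hence
\begin{equation}\label{eq:coprime}
\text{a prime of height one contains at most one of } s,\ t,\ \alpha,\ \beta .
\end{equation}
The definition of $V$ can be written as
\begin{equation}\label{eq:relation}
s^3v=\alpha^2V-\beta\,(tu+su^6).
\end{equation}
Thus $K'[u,V]=K'[u,v]$, and $u,V$ are algebraically independent over $K'$. Put
$\delta=s^3\beta^2$.

\begin{lem}\label{lem:nilpotent}
Let $C$ be a Noetherian ring and $\fn\subset C$ a nilpotent ideal. Suppose that $H\in C[X,Y]$
is congruent modulo $\fn$ to $\varepsilon X+h(Y)$, where $\varepsilon\in C^\times$ and
$h\in C[Y]$. Then the map $C[Y]\to C[X,Y]/(H)$ is bijective. If $P\in C[Y]$ is the preimage
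of the class of $X$, then $(H)=(X-P)$.
\end{lem}

\begin{proof}
The $C[Y]$-algebra endomorphism $X\mapsto H$ of $C[X,Y]$ is surjective modulo $\fn$, hence
surjective. As $C[X,Y]$ is Noetherian, it is an automorphism. This gives the first claim.
Further, $X-P\in(H)$, and $C[Y]$ maps isomorphically onto the quotients by both ideals. So
the two ideals are equal.
\end{proof}

\begin{lem}\label{lem:local}
There are $q\in R'$ and $Q\in R'[Y]$ such that the elements
\[
u_1=u-Q(V),\qquad W=\frac{u_1-t^{-5}q\,V}{\delta}
\]
have the following property. For every prime $\fp$ of $R'$ of height one,
\begin{itemize}
\item[\rm(a)] if $\delta\notin\fp$, then $B_\fp=R'_\fp[u,V]=R'_\fp[u_1,V]$;
\item[\rm(b)] if $\delta\in\fp$, then $B_\fp=R'_\fp[W,V]$.
\end{itemize}
\end{lem}

\begin{proof}
We first work with indeterminates $S,T$ in place of $s,t$. Set
\[
a=T^2+ST+\theta S^2,\qquad b=T^2+ST+\bar\theta S^2,\qquad
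C=\Lambda'[S,T,T^{-1}]/(S^3b^2).
\]
Since $b\equiv T^2 \bmod S$, we have $C=C_1\times C_2$ with $C_1=C/(S^3)$ and $C_2=C/(b^2)$.
Moreover, $S$ is invertible in $C_2$. Consider the polynomials
\begin{align*}
H_1&=a^2Y-b\,(TX+SX^6),\\
H_2&=S^3X+a\,\bigl(T\cdot S^{-3}H_1+S\cdot(S^{-3}H_1)^6\bigr).
\end{align*}
By \eqref{eq:relation}, the substitution $(S,T,X,Y)\mapsto(s,t,u,V)$ takes $H_1$ to $s^3v$
and $H_2$ to $\beta^2\bar V$.

Regard $H_i$ as an element of $C_i[X,Y]$. Modulo $S$ we have $H_1\equiv-T^3X+T^4Y$. Modulo $b$
the polynomial $H_1$ does not involve $X$, so $H_2$ is congruent to $S^3X$ plus a polynomial
in $Y$. Lemma~\ref{lem:nilpotent} gives $P_i\in C_i[Y]$ with
\begin{equation}\label{eq:ideals}
(H_i)=(X-P_i)\quad\text{in } C_i[X,Y],\qquad i=1,2.
\end{equation}
Write $P=(P_1,P_2)=\sum_dp_dY^d\in C[Y]$.

We use two gradings, in both of which $\Lambda'$ has degree zero. The first is a
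$\mathbb Z$-grading, in which $S,T,X,Y$ have degrees $1,1,0,-1$. The second is a
$\mathbb Z/5$-grading, in which they have degrees $0,0,1,1$. Both $H_1$ and $H_2$ are
homogeneous, of degree $3$ for the first grading and of degree $1$ for the second. So the
isomorphisms $C_i[Y]\to C_i[X,Y]/(H_i)$ preserve both gradings, and $P$ is homogeneous of the
same degrees as $X$. Therefore $p_d=0$ unless $d\equiv1\bmod5$, and $p_d$ has degree $d$ for
the first grading.

The form $S^3b^2$ has degree $7$, and its coefficient at $S^7$ is the unit $\bar\theta^2$.
Hence the degree $d$ part of $C$ is spanned over $\Lambda'$ by the monomials $S^jT^{d-j}$
with $0\le j\le6$. For $d\ge6$ these monomials contain no negative power of $T$. So the
elements $p_d$ with $d\ge6$, and also $T^5p_1$, are represented by polynomials in
$\Lambda'[S,T]$. Choose such representatives and evaluate them at $(s,t)$. Put
\[
Q=\sum_{d\ge6}p_d(s,t)\,Y^d\in R'[Y],\qquad q=(T^5p_1)(s,t)\in R'.
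\]

To prove (a), let $\delta\notin\fp$. Then $\bar V\in R'_\fp[u,v]$, and $v\in R'_\fp[u,V]$ by
\eqref{eq:relation}. Thus $B_\fp=R'_\fp[u,V]$. This ring equals $R'_\fp[u_1,V]$, because $Q$
has coefficients in $R'$.

To prove (b), let $\delta\in\fp$ and write $O=R'_\fp$. By \eqref{eq:coprime}, $t$ and $\alpha$
are units of $O$, and there are two cases.
\begin{itemize}
\item $s\in\fp$. Then $\beta$ is a unit and $\bar V\in O[u,v]$, so $B_\fp=O[u,V][v]$. Put $i=1$.
\item $\beta\in\fp$. Then $s$ is a unit and $v\in O[u,V]$, so $B_\fp=O[u,V][\bar V]$. Put $i=2$.
\end{itemize}
In both cases
\[
B_\fp=O[u,V][h/\delta],\qquad\text{where } h=H_i(s,t,u,V)\in O[u,V].
\]
The substitution $(S,T)\mapsto(s,t)$ defines a homomorphism $C_i\to O/(\delta)$. Applying it
to \eqref{eq:ideals}, we get an equality of ideals $(\delta,h)=(\delta,\delta W)$ in $O[u,V]$.
Hence $B_\fp=O[u,V,W]$. Finally, $u=\delta W+t^{-5}qV+Q(V)$ lies in $O[W,V]$. This proves (b).
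\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:split}]
Consider the $R'$-submodule
\[
E=\Bigl\{\frac{xV+yu_1}{\delta}\ \Bigm|\ x,y\in R',\ \ t^5x+qy\in\delta R'\Bigr\}
\]
of $K'V\oplus K'u_1$. It is isomorphic to the kernel of the map
\[
(R')^3\to R',\qquad (x,y,z)\mapsto t^5x+qy-\delta z.
\]
The ring $R'$ has global dimension two, so $E$ is projective of rank two. It is therefore free:
in case (L) the ring $R'$ is local, and in case (P) all finitely generated projective
$k'[s,t]$-modules are free by \cite{Ses}. Let $z_1,z_2$ be a basis of $E$.

Let $\fp$ be a prime of height one. If $\delta\notin\fp$, then $u_1,V$ is a basis of $E_\fp$.
If $\delta\in\fp$, then $t$ is a unit of $R'_\fp$. In this case the condition on $(x,y)$ says that
$x=-t^{-5}qy+\delta x'$ with $x'\in R'_\fp$, and the corresponding element of $E_\fp$ is
$yW+x'V$. So $W,V$ is a basis of $E_\fp$. In both cases Lemma~\ref{lem:local} gives
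$B_\fp=R'_\fp[z_1,z_2]$.

In particular $K'[z_1,z_2]=K'[u,v]$, so $z_1,z_2$ are algebraically independent over $K'$.
The normal domain $R'$ is the intersection of the rings $R'_\fp$. Comparing coefficients, we
obtain $A'=R'[z_1,z_2]$.
\end{proof}

\section{A lemma on initial forms}\label{sec:lemma}

The associated graded ring of $\widehat R'$ is a polynomial ring $k'[s,t]$; we keep the letters
$s,t,\alpha,\beta$ for the initial forms of these elements. Each $c\in L^\times$ has an initial
form $\ini(c)\in k'(s,t)$, which is a homogeneous rational function of degree $\ord(c)$.

Assign real weights $\omega=(\omega_1,\dots,\omega_n)$ to variables $X_1,\dots,X_n$. For a
non-zero polynomial $g=\sum_Ic_IX^I$ over $L$, put
\[
\nu_\omega(g)=\min_I\,\bigl(\ord(c_I)+I\cdot\omega\bigr),\qquad
\ini_\omega(g)=\sum\ini(c_I)X^I,
\]
where the sum runs over the indices $I$ at which the minimum is attained. Then $\nu_\omega$ is a
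valuation and $\ini_\omega$ is multiplicative. We shall also use the usual rule for sums. Let
$g=\sum g_j$, let $\lambda=\min_j\nu_\omega(g_j)$, and let $\Sigma$ be the sum of the forms
$\ini_\omega(g_j)$ with $\nu_\omega(g_j)=\lambda$. If $\Sigma\ne0$, then
$\nu_\omega(g)=\lambda$ and $\ini_\omega(g)=\Sigma$.

For the variables $u,v$ with both weights zero we omit $\omega$. This agrees with the
definition of $\nu$ in Section~\ref{sec:main}. The \emph{top form} of a non-zero polynomial
in $u,v$ is its homogeneous component of highest total degree in $u,v$.

\begin{lem}\label{lem:initial}
Let $w\in L[u,v]$ be a coordinate. Then the top form of $\ini(w)$ is equal to $c\,\ell^D$, where
$c\in k'(s,t)^\times$, $D\ge0$, and $\ell$ is a linear form in $u,v$ with coefficients in $k'(s,t)$.
\end{lem}

\begin{proof}
Let $f$ be this top form and $D$ its degree. We may assume $D\ge1$. Choose $\eta>0$ with
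$\eta\deg w<1$, and let $\omega$ give both $u$ and $v$ the weight $-\eta$. Since $\ord$ takes
integer values, $\ini_\omega(w)=f$.

Write $L[u,v]=L[w,w']$. Let $\varphi:L[u,v]\to L[u,v,Z]$ be the $L$-algebra homomorphism with
$\varphi(w)=w$ and $\varphi(w')=w'+Z$. Then
\[
\varphi(u)=u+\sum_{j\ge1}g_jZ^j,\qquad \varphi(v)=v+\sum_{j\ge1}h_jZ^j,
\]
where the $g_j,h_j\in L[u,v]$ are not all zero. Extend $\omega$ by giving $Z$ the least real
weight for which all the non-zero terms $g_jZ^j$ and $h_jZ^j$ have $\nu_\omega\ge-\eta$. For at
least one term equality holds. Thus $\nu_\omega(\varphi(u))=\nu_\omega(\varphi(v))=-\eta$ and
\[
\ini_\omega(\varphi(u))=u+\Delta_1,\qquad \ini_\omega(\varphi(v))=v+\Delta_2,
\]
where $\Delta_1,\Delta_2\in k'(s,t)[u,v,Z]$ are divisible by $Z$ and are not both zero.

We have $w(\varphi(u),\varphi(v))=w(u,v)$. Expand the left side along the monomials of $w$. The
initial forms of the terms of least weight add up to $f(u+\Delta_1,v+\Delta_2)$, and this sum is
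non-zero, as one sees by putting $Z=0$. By the rule for sums,
\[
f(u+\Delta_1,v+\Delta_2)=f(u,v).
\]

Factor $f=\ell_1\cdots\ell_D$ into linear forms over an algebraic closure of $k'(s,t)$. The
product of the polynomials $\ell_i(u,v)+\ell_i(\Delta_1,\Delta_2)$ is non-zero and has degree
zero in $Z$. So each of them has degree zero in $Z$, and hence $\ell_i(\Delta_1,\Delta_2)=0$
for all $i$. Choose a monomial in $u,v,Z$ whose coefficients $e_1,e_2\in k'(s,t)$ in
$\Delta_1,\Delta_2$ are not both zero. Then $\ell_i(e_1,e_2)=0$ for all $i$. So every $\ell_i$
is proportional to $\ell=e_2u-e_1v$, and the lemma follows.
\end{proof}

\section{Proof of Theorem~\ref{thm:positive}}\label{sec:positive}

For an irreducible polynomial $\pi\in k'[s,t]$, let $\ord_\pi$ be the corresponding discrete
valuation of $k'(s,t)$. The form $\alpha\in k'[s,t]$ is coprime to $s\beta$. It is square-free,
because its discriminant $1-4\theta$ is non-zero in $k'$. We first bound the poles of initial
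forms of arbitrary elements of $\widehat A'$.

\begin{lem}\label{lem:poles}
Let $w\in\widehat A'$ be non-zero, and let $\sum_{n=0}^Dc_nu^nv^{D-n}$ be the top form of
$\ini(w)$. Let $\pi\in k'[s,t]$ be irreducible.
\begin{itemize}
\item[\rm(a)] If $\pi$ does not divide $\alpha\beta$, then $\ord_\pi(c_n)\ge0$ for all $n$.
\item[\rm(b)] If $\pi$ divides $\alpha$, then $\ord_\pi(c_n)\ge-2\lfloor n/6\rfloor$ for all $n$.
\end{itemize}
\end{lem}

\begin{proof}
If $\alpha\beta\notin\fp$, then $B_\fp=R'_\fp[u,v]$. If $s\beta\notin\fp$, then
$B_\fp=R'_\fp[u,V]$ by Lemma~\ref{lem:local}(a). Intersecting over these two sets of primes, we
see that $z_1$ and $z_2$ lie both in $R'[1/\alpha\beta][u,v]$ and in $R'[1/s\beta][u,V]$. Hence
\[
\widehat A'\subset\widehat R'[1/\alpha\beta][u,v],\qquad
\widehat A'\subset\widehat R'[1/s\beta][u,V].
\]
The first inclusion gives (a).

By \eqref{eq:relation} we have $s\beta u^6=\alpha^2V-s^3v-t\beta u$. Using this relation
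repeatedly to lower the exponent of $u$, we can write
\[
w=\sum b_{ijl}\,u^iv^jV^l,\qquad 0\le i\le5,\quad j,l\ge0,\quad
b_{ijl}\in\widehat R'[1/s\beta].
\]
The three coefficients of $V$ all have order $-1$. So the top form of $\ini(u^iv^jV^l)$ is
\[
(s\beta/\alpha^2)^l\,u^{i+6l}v^j.
\]
Different triples $(i,j,l)$ give different monomials $u^{i+6l}v^j$. Consequently no cancellation
can occur among these top forms, and the polynomials $\ini(u^iv^jV^l)$ are linearly independent
over $k'(s,t)$. By the rule for sums, $\ini(w)$ is the sum of some of the products
$\ini(b_{ijl})\ini(u^iv^jV^l)$. It follows that each non-zero $c_n$ has the form
\[
c_n=\ini(b_{ijl})\,(s\beta/\alpha^2)^l\qquad\text{with } l=\lfloor n/6\rfloor.
\]
Here $\ini(b_{ijl})\in k'[s,t][1/s\beta]$. If $\pi$ divides $\alpha$, then
$\ord_\pi(\alpha)=1$ and $\ord_\pi(s\beta)=0$. This gives (b).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:positive}]
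Let $f=\sum_{n=0}^Dc_nu^nv^{D-n}$ be the top form of $\ini(w)$. The bar preserves $\ord$. It
commutes with taking initial forms, where it acts on $k'(s,t)$ through the Galois group of
$k'/k$. Since $\bar w=w$ and the bar interchanges $u$ and $v$, we get $c_0=\bar c_D$.

By Lemma~\ref{lem:initial}, $f=c\,\ell^D$ with $\ell$ defined over $k'(s,t)$. So at least one of
$c_0,c_D$ is non-zero. As they are conjugate, both are non-zero, and
\[
c_0=\gamma^Dc_D\qquad\text{for some }\gamma\in k'(s,t)^\times.
\]
We claim that $c_0c_D$ lies in $k'[s,t]$. We must show that $\ord_\pi(c_0c_D)\ge0$ for every
irreducible $\pi\in k'[s,t]$.

If $\pi$ does not divide $\alpha\beta$, this is Lemma~\ref{lem:poles}(a).

Suppose that $\pi$ divides $\alpha$. Lemma~\ref{lem:poles}(b) gives
\[
\ord_\pi(c_0)\ge0,\qquad \ord_\pi(c_D)\ge-D/3.
\]
If $\ord_\pi(c_D)\ge0$, we are done. Otherwise
$D\ord_\pi(\gamma)=\ord_\pi(c_0)-\ord_\pi(c_D)>0$. The integer $\ord_\pi(\gamma)$ is then at
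least $1$, and
\[
\ord_\pi(c_0c_D)=D\ord_\pi(\gamma)+2\ord_\pi(c_D)\ge D-2D/3\ge0.
\]

Suppose that $\pi$ divides $\beta$. Then $\bar\pi$ divides $\alpha$. Since $c_0c_D$ is fixed by
the bar, $\ord_\pi(c_0c_D)=\ord_{\bar\pi}(c_0c_D)\ge0$. The claim is proved.

Both $c_0$ and $c_D$ are homogeneous of degree $\nu(w)$. Thus $c_0c_D$ is a non-zero
homogeneous polynomial of degree $2\nu(w)$, and so $\nu(w)\ge0$.
\end{proof}

\section{Proof of Theorems~\ref{thm:main} and \ref{thm:global}}\label{sec:final}

\begin{proof}
We check assertions (i)--(iii) of Theorem~\ref{thm:main} for the algebra $A$ of
Construction~\ref{con:A}, in both cases (L) and (P). In case (P) they contain
Theorem~\ref{thm:global}.

The extension $R'/R$ is Galois of degree two, and the bar is a semilinear involution of the
$R'$-algebra $A'$. Galois descent gives $A\otimes_RR'=A'$. So (i) follows from
Theorem~\ref{thm:split}.

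The algebra $A\otimes_RK$ is the ring of invariants of the bar in $K'[u,v]$. The elements
$x=u+v$ and $y=\theta u+\bar\theta v$ are invariant, and $R'[x,y]=R'[u,v]$ because
$\theta-\bar\theta$ is a unit. Hence $A\otimes_RK=K[x,y]$, which is (ii).

Assume, contrary to (iii), that $A\otimes_R\widehat R=\widehat R[w_1,w_2]$. Then
$\widehat A'=\widehat R'[w_1,w_2]$, and therefore $L[u,v]=L[w_1,w_2]$. So $w_1$ and $w_2$ are
coordinates which lie in $\widehat A'$ and are fixed by the bar. By
Theorem~\ref{thm:positive}, $\nu(w_1)\ge0$ and $\nu(w_2)\ge0$. The valuation $\nu$ is also
non-negative on $\widehat R'$, so it is non-negative on all of $\widehat A'$. But $V$ belongs to
every $B_\fp$, hence to $A'$, and $\nu(V)=-1$. This contradiction proves (iii).

By (i), $A$ defines a class in $H^1_\et(R,\bG)$. This class becomes trivial over $K$ by (ii),
and it is non-trivial by (iii).
\end{proof}

\section{The bundle away from the closed point}\label{sec:complements}

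We keep Notation~\ref{not:R} and Construction~\ref{con:A}.

\begin{prop}\label{prop:punctured}
For every prime $\fq\ne\fm$ of $R$, the plane bundle $A\otimes_RR_\fq$ is trivial.
\end{prop}

\begin{proof}
The case $\fq=0$ was treated above, so let $\fq\ne0$. Put $O=R_\fq$, $O'=O\otimes_RR'$ and
$J=\alpha\beta\in R$. By Theorem~\ref{thm:split}, $A'\otimes_RO$ is the intersection of the rings
$B_\fp$ over the height one primes $\fp$ of $O'$. So it suffices to find two elements fixed by the
bar which generate each of these rings $B_\fp$ over $R'_\fp$. If $J\notin\fq$, the elements $u+v$
and $\theta u+\bar\theta v$ will do.

Let $J\in\fq$. Then $s$ is a unit of $O$, since $\fq\ne\fm$. Hence $\alpha$ and $\beta$ are
comaximal in $O'$, and
\[
O'/(J^2)=O'/(\alpha^2)\times O'/(\beta^2).
\]
The bar interchanges the two factors, and its ring of invariants is $O/(J^2)$. So the map
$O/(J^2)\to O'/(\alpha^2)$ is bijective. Choose $g\in O[X]$ with
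$g\equiv\beta(tX+sX^6)\bmod\alpha^2$. Applying the bar, we get
$g\equiv\alpha(tX+sX^6)\bmod\beta^2$.

Choose $e\in O'$ with $e\equiv1\bmod\alpha^2$ and $e\equiv0\bmod\beta^2$. The elements
\[
x=eu+\bar ev,\qquad y=\bar eu+ev,\qquad h=s^3y+g(x)
\]
are fixed by the bar. The determinant $e^2-\bar e^2$ is a unit modulo $J$, and $J$ lies in the
Jacobson radical of $O'$. Thus $O'[u,v]=O'[x,y]=O'[x,h]$. In this ring
\[
h\equiv\alpha^2V\bmod\alpha^2,\qquad h\equiv\beta^2\bar V\bmod\beta^2.
\]
Therefore $B_\fp=R'_\fp[x,h/J^2]$ for every height one prime $\fp$ of $O'$, as required.
\end{proof}

\begin{rem}
The fibre $A/\fm A$ becomes a polynomial ring over $k'$, so it is a polynomial ring over $k$
by Kambayashi's theorem \cite{Ka}. Thus $A\otimes_R\widehat R$ is a non-trivial $\bG$-torsor over
a complete local ring whose closed fibre is trivial. For a smooth affine group scheme this is
ruled out by Hensel's lemma.
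\end{rem}

\begin{rem}
Lemma~\ref{lem:initial} relies on the factorization of binary forms, and our argument says
nothing about bundles with fibre $\Aff^n$ for $n\ge3$. We also do not decide whether the algebra
$A$ of Theorem~\ref{thm:global}, regarded only as a $k$-algebra, is a polynomial ring in four
variables.
\end{rem}

\end{document}
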